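\documentclass[10pt, leqno]{article}
\usepackage{amsmath, amssymb}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tfh}{\widetilde{\mathfrak{h}}}
\newcommand\Disc{\operatorname{Disc}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Cl{\operatorname{Cl}}
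\newcommand\sq{\operatorname{sq}}
\newcommand\ct{\operatorname{ct}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\title{Unipotent flows and almost prime discriminants of cubic and quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the squarefree discriminants of cubic and quartic fields, counted with smooth weights, have {\itshape levels of distribution} $\frac{336}{647} - \epsilon$ and $\frac{33}{128} - \epsilon$. The previous records were $\frac12 - \epsilon$ and $\frac{7}{48} - \epsilon$. The proof uses the divergence of nearby orbits of a unipotent flow in place of Poisson summation.

It follows that $\gg \frac{X}{\log X}$ cubic fields have a squarefree discriminant of absolute value at most $X$ with at most two prime factors. The same holds for quartic fields with four prime factors.
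\end{abstract}

The purpose of this paper is to prove the following two theorems.

\begin{theorem}\label{thm:ap3}
For all large $X$, there are $\gg \frac{X}{\log X}$ cubic fields $K$ with $|\Disc(K)| \leq X$ for which $\Disc(K)$ is squarefree and has at most $2$ prime factors.
\end{theorem}

\begin{theorem}\label{thm:ap4}
For all large $X$, there are $\gg \frac{X}{\log X}$ quartic fields $K$ with $|\Disc(K)| \leq X$ for which $\Disc(K)$ is squarefree and has at most $4$ prime factors.
\end{theorem}

These improve the results of Taniguchi and Thorne \cite{TT}, who obtained $3$ and $8$ prime factors, and who observed that Greaves's sieve would reduce the $8$ to $7$. Belabas and Fouvry \cite{BF} had earlier obtained $7$ in the cubic case. Fewer prime factors were known only in sparse families. Anderson, Gafni, Lemke Oliver, Lowry-Duda, Shakan, and Zhang \cite{AGLLSZ} reached $5$ for quartic fields, with a weaker lower bound for the number of fields. For cubic fields one can reach $2$ by fixing three coefficients of a binary cubic form and applying Iwaniec's theorem on quadratic polynomials \cite{Iw}, but this gives only $O(X^{1/2})$ fields.

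As in \cite{TT}, the theorems follow from a weighted sieve and a {\itshape level of distribution}: an estimate, on average over $q \leq X^{\alpha}$, for the number of discriminants divisible by $q$. The levels in \cite{TT} are any $\alpha < \frac12$ for cubic fields and any $\alpha < \frac{7}{48}$ for quartic fields. The first was extended to unsmoothed counts by Bhargava, Taniguchi, and Thorne \cite{BTT}. Koymans, Lemke Oliver, Sofos, and Thorne \cite{KLST} pushed it to $q < X^{1/2} (\log X)^{-5}$, and pointed out the difficulty of going further. Our main result, Theorem \ref{thm:ld}, allows any $\alpha < \alpha_n$ for smoothed counts of fields of degree $n$, where
\[
\alpha_3 = \frac{336}{647} = 0.5193\dots, \qquad \alpha_4 = \frac{33}{128} = 0.2578\dots.
\]
The argument has four steps.

\begin{enumerate}
\item
Cubic rings are parametrized by binary cubic forms, and quartic rings by pairs of conics. Apart from degenerate cases, $q$ divides the discriminant when there is a double root, or a point of tangency, modulo $q$. Prescribing its position defines a lattice. For each $q$ these lattices lie on one closed orbit of $H = \SL_{n-1}(\R)$.

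\item
Once $q$ exceeds $X^{1/2}$ or $X^{1/4}$ respectively, the expected number $v$ of relevant points in one lattice is less than $1$, so no estimate for individual lattices can succeed. However, the spectral gap shows that the average over a whole $H$-orbit is well approximated by the average along most unipotent segments whose length is a suitable power of $1/v$.

\item
The group $H$ lies in a larger group $\tH$, equal to $\Sp_4(\R)$ or $\SL_6(\R)$, which does {\itshape not} preserve the discriminant. By the pigeonhole principle, two of our lattices stay close together along such a segment, and later drift apart in a direction transverse to $H$. Comparing them before and after the drift shows that our counting function is almost invariant under $\tH$.

\item
As $\tH$ has an open orbit, the counting function is then almost proportional to $X$. We may therefore increase $X$, keeping $q$ fixed, until the count is trivial.
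\end{enumerate}

The idea that nearby generic points produce additional invariance comes from Ratner's work \cite{Ra}, and the effective form we adapt is due to Einsiedler, Margulis, and Venkatesh \cite{EMV}. Their theorem has an unspecified exponent, whereas the sieve requires $\alpha > 0.5114$ and $\alpha > 0.2567$. We reach these values by applying the pigeonhole principle to boxes adapted to the flow, by using $L^2$ norms on the closed orbits themselves, and by comparing lattices belonging to {\itshape different} moduli $q$.

\medskip
{\itshape Organization of this paper.}
We treat the cubic and quartic cases together. Section \ref{sec:properties} describes the two representations, and Section \ref{sec:ld} states the level of distribution and the sieve. Sections \ref{sec:mult} and \ref{sec:skew} show that degenerate forms and degenerate lattices contribute little. Section \ref{sec:ergodic} carries out the second step above. Section \ref{sec:drift} carries out the third, and contains the main idea. In Section \ref{sec:conclusion} we finish the proofs.

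\medskip
{\itshape Remark.}
In both theorems the signature of $K$ may be prescribed. One expects $\gg \frac{X}{\log X}$ fields of {\itshape prime} discriminant, and we do not prove this, or even that there are infinitely many. By the parity phenomenon no level of distribution can imply it alone, so Theorem \ref{thm:ap3} is the limit of this kind of input. Theorem \ref{thm:ap4} falls short of that limit: to reach three prime factors the weighted sieve would need a level greater than $\frac13$.

\medskip
{\itshape Notation.}
Throughout, $p$ is a prime and $q$ is an {\itshape odd squarefree} positive integer. We write $q \sim Q$ for $Q < q \leq 2Q$, and $\nu(j)$ for the number of prime factors of $j$. The content of an integral form $f$ is $\ct(f)$, and the successive minima of a lattice are $\lambda_1 \leq \lambda_2 \leq \cdots$. The parameter $T$ is large. Implied constants may depend on $\epsilon$, on $\alpha$, and on fixed test functions and compact sets, but never on a modulus.

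\section{The two representations and the properties we need}\label{sec:properties}

Let $n \in \{3, 4\}$ and $k = n - 1$. Let $W$ be the space of forms of degree $e$ in $k$ variables, with $e$ as in the table below, and let $V = W^{k-1}$. Thus $V$ consists of binary cubic forms or of pairs $(A, B)$ of ternary quadratic forms. In the second case $\Disc(A, B)$ is the discriminant of the binary cubic form $4 \det(sA + tB)$. In both cases $\Disc$ is an irreducible polynomial of degree $d = \dim V$, and we write $V^{\circ} = \{ x \in V(\R) : \Disc(x) \neq 0 \}$.
\[
\begin{array}{c | c c c c c c c}
n & k & e & m = \dim W & d & b = 2d/m & \kappa & \sigma \\ \hline
3 & 2 & 3 & 4 & 4 & 2 & 21 & 25/32 \\
4 & 3 & 2 & 6 & 12 & 4 & 33 & 1
\end{array}
\]
The constants $\kappa$ and $\sigma$ are explained below. In terms of them,
\begin{equation}\label{eq:alpha}
1/\alpha_n = b (1 - \sigma/\kappa).
\end{equation}
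The group $H = \SL_k(\R)$ acts faithfully on $W(\R)$ and $V(\R)$ by $(gf)(z) = f(g^{-1} z)$. We put $\Gamma = \SL_k(\Z)$ and give $H/\Gamma$ volume $1$.

\begin{enumerate}
\item ({\itshape Parametrization of rings.})
Let $G$ be $\GL_2$, with its action twisted by $\det^{-1}$, if $n = 3$. Let it be $\GL_2 \times \GL_3$ modulo the kernel of its action if $n = 4$. We use the following facts from \cite{WY, HCL3, Wood, BST}. Over a field of characteristic zero, the orbits with $\Disc(x) \neq 0$ correspond to the \'etale algebras $K_x$ of degree $n$, and the stabilizer of $x$ is $\Aut(K_x)$. Over $\Z$ or $\Z_p$, such an $x$ determines an order in $K_x$ of discriminant $\Disc(x)$, whose reduction modulo $p$ depends only on $x \bmod p$. The maximal order comes from exactly one integral orbit, and its integral stabilizer is all of $\Aut(K_x)$. We call $x \in V(\Z) \cap V^{\circ}$ {\itshape irreducible} if $K_x$ is a field.

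The Jacobian of the orbit map at $x_0$ is a relative invariant of degree $d$, and so is a constant multiple of $\Disc(x_0)$. Giving $G(\Z_p)$ volume $1$, we therefore have for $w \geq 0$
\begin{equation}\label{eq:jacobian}
\int_{G(\Q_p)} w(\gamma x_0) \, |\Disc(\gamma x_0)|_p \, d\gamma = c_p \, \#\Aut(K_{x_0}) \int_{G(\Q_p) x_0} w(x) \, dx,
\end{equation}
where $c_p \asymp 1$ does not depend on $x_0$.

\item ({\itshape Flags and lattices.})
A {\itshape flag} modulo $p$ is a point of $\mathbb{P}^{k-1}(\F_p)$ together with an $\F_p$-line through it. (For $k = 2$ the line is all of $\mathbb{P}^1$.) Let $\cF_q$ be the product over $p \mid q$ of the sets of flags. The group $\Gamma$ acts transitively on $\cF_q$, and
\[
q^{b-1} \leq \#\cF_q \ll q^{b - 1 + \epsilon}, \qquad \sum_{q \sim Q} \#\cF_q \ll Q^b.
\]
For $\xi \in \cF_q$, let $M_\xi$ consist of those $f \in W(\Z)$ whose restriction to the line vanishes to order at least two at the point, modulo each $p \mid q$. This lattice has index $q^2$, and $V_\xi := M_\xi^{k-1}$ has index $q^b$ in $V(\Z)$. We put
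\[
N_q(x) = \#\{ \xi \in \cF_q : x \in V_\xi \}, \qquad N(x) = \sum_q N_q(x) = \prod_{p} (1 + N_p(x)),
\]
with the convention $N_2 = 0$.

\item ({\itshape A larger group.})
For $n = 4$ let $\tH = \SL(W(\R))$. For $n = 3$ let $\tH$ be the symplectic group of the $H$-invariant pairing
\begin{equation}\label{eq:pairing}
[f, f'] = 3 f_0 f'_3 - f_1 f'_2 + f_2 f'_1 - 3 f_3 f'_0, \qquad f = \sum_i f_i z_1^{3-i} z_2^i.
\end{equation}
This pairing takes values in $q\Z$ on each $M_\xi$. In both cases $V^{\circ}$ lies in an open $\tH$-orbit. The Lie algebra of $\tH$ decomposes under $H$ as $\tfh = \fh \oplus \fr$, where $\fh$ is the Lie algebra of $H$, and $\fr$ is absolutely irreducible of dimension $7$ or $27$.

Let $u_s \in H$ be the elementary matrix with $s$ in position $(1, 2)$. For $n = 3$, $\Ad(u_s)$ acts on $\fr$ as a single Jordan block. For $n = 4$, $W$ has blocks of sizes $3, 2, 1$, so by the Clebsch--Gordan formula $\fr$ has blocks of sizes $5, 4, 4, 3, 3, 3, 2, 2, 1$. The number $\kappa$ is the sum of $\binom{j}{2}$ over the block sizes $j$. Hence for $S \geq 1$
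\begin{equation}\label{eq:bowen}
\Vol \{ Z \in \fr : |\Ad(u_s) Z| \leq \eta \text{ for } 0 \leq s \leq S \} \asymp \eta^{\dim \fr} S^{-\kappa}.
\end{equation}

\item ({\itshape The spectral gap.})
Let $\cY_q$ be the quotient of $H \times \cF_q$ by the relations $(g, \xi) \sim (g \gamma^{-1}, \gamma \xi)$ for $\gamma \in \Gamma$, and let $\mu_q$ be its $H$-invariant probability measure. It is the quotient of $H$ by a congruence subgroup. For $R \geq 1$, let $\chi_R$ be a smooth probability density on $H$, supported within $1/R$ of the identity, whose derivatives of each fixed order are $\ll R^{O(1)}$. Write $(\chi_R * F)(y) = \int \chi_R(h) F(hy) \, dh$. If $F \in L^2(\cY_q)$ is real with mean zero and $F' = \chi_R * F$, then uniformly in $q$
\begin{equation}\label{eq:gap}
\int F'(u_s y) F'(y) \, d\mu_q(y) \ll R^{O(1)} (1 + |s|)^{-\sigma + \epsilon} \| F \|_2^2.
\end{equation}
For $n = 3$ this is the bound of Kim and Sarnak \cite[Appendix 2]{Kim}, with $\sigma = 1 - 2 \cdot \frac{7}{64}$. For $n = 4$ it holds because a unitary representation of $\SL_3(\R)$ without invariant vectors is tempered when restricted to the upper left $\SL_2(\R)$; see \cite[Chapter V, \S 3.3]{HT}.
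\end{enumerate}

\begin{lemma}\label{lem:local}
For odd $p$ we have $N_p(x) = 0$ if $p \nmid \Disc(x)$, and $N_p(x) = 1$ if $p \, \| \Disc(x)$. For all $p$,
\[
\int_{x \in V(\Z_p), \ p^2 \mid \Disc(x)} (1 + N_p(x))^2 \, dx \ll p^{-2}.
\]
\end{lemma}

\begin{proof}
A binary form has no multiple root modulo $p$ if $p$ does not divide its discriminant, and exactly one if $p$ divides it exactly once. This proves the first claim for $n = 3$. If $n = 4$ and $p^2 \nmid \Disc(A, B)$, some member of the pencil is nonsingular modulo $p$. Acting by $G(\Z_p)$, we may take $A = z_2^2 - z_1 z_3$. Then $N_p(A, B)$ counts the multiple roots in $\mathbb{P}^1(\F_p)$ of the binary quartic form $B(s^2, st, t^2)$, whose discriminant is $\Disc(A, B)$ up to a unit.

Since $\Disc$ is irreducible, the domain of integration has volume $O(p^{-2})$. So it suffices to bound the mean of $N_p (N_p - 1)$, which is the sum of the densities of $V_\xi \cap V_{\xi'}$ over $\xi \neq \xi'$. For $n = 3$ this is $\ll p^2 p^{-4}$. For $n = 4$, two distinct flags impose four independent conditions on a conic, unless they share their point or their line, in which case they impose three. The sum is therefore $\ll p^6 p^{-8} + p^4 p^{-6}$.
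\end{proof}

\begin{lemma}\label{lem:nondiv}
There is $c > 0$ such that, uniformly in $q$ and $\rho > 0$,
\[
\mu_q \{ (g, \xi) : \lambda_1(q^{-2/m} g M_\xi) < \rho \} \ll \rho^c.
\]
\end{lemma}

\begin{proof}
The lattice $\Lambda = q^{-2/m} g M_\xi$ is unimodular. We use a theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}: if for each primitive sublattice $\Lambda' \subseteq \Lambda$ the covolume of $u_s \Lambda'$ is at least $1$ for some $s \in [0, S]$, then $\lambda_1(u_s \Lambda) < \rho$ for a proportion $O(\rho^c)$ of $s \in [0, S]$. The constants depend only on $m$.

The conjugates of the $u_s$ generate $H$, which acts irreducibly on $W(\R)$. So for almost every $g$, no sublattice of rank strictly between $0$ and $m$ spans a subspace invariant under the flow. The covolume of each such sublattice then tends to infinity with $s$. Only finitely many start below $1$, so the hypothesis holds for all large $S$. Now integrate against the invariant measure $\mu_q$ and let $S \rightarrow \infty$.
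\end{proof}

\section{The level of distribution and Greaves's sieve}\label{sec:ld}

Fix $\phi \in C_c^{\infty}(V^{\circ})$. Put $a(j) = 0$ if $j$ is not squarefree, and otherwise
\begin{equation}\label{eq:aj}
a(j) = \int_{H/\Gamma} \sum_{\substack{x \in V(\Z) \text{ irreducible} \\ |\Disc(x)| = j}} \phi(g x X^{-1/d}) \, dg.
\end{equation}
This is the smoothed count of \cite{TT}, restricted to fields and averaged over $H/\Gamma$. It is a weighted count of the degree $n$ fields with $|\Disc(K)| = j$, and for $n = 3$ the weight is a smooth function of $\Disc(K)/X$. Squarefree discriminants are odd, so only odd moduli matter. Define
\[
\mathfrak{S} = \prod_p \Vol\{ x \in V(\Z_p) : p^2 \nmid \Disc(x) \} > 0, \qquad \omega(q) = \prod_{p \mid q} \frac{1}{p + 1}.
\]

\begin{theorem}[Level of distribution]\label{thm:ld}
For each $\alpha < \alpha_n$ there is $\delta > 0$ such that
\begin{equation}\label{eq:ld}
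\sum_{q \leq X^{\alpha}} \Big| \sum_{j \equiv 0 \ (q)} a(j) - \omega(q) C X \Big| \ll X^{1 - \delta},
\end{equation}
where $C = \mathfrak{S} \int \phi$.
\end{theorem}

We combine this with the following case of the weighted linear sieve of Greaves; see \cite[Theorem 1 and (1.4)]{Gr86} and \cite[Chapter 5]{Gr}.

\begin{theorem}[Greaves]\label{thm:greaves}
Let $a(j) \geq 0$ be any weights, supported on odd squarefree $j \leq X$, which satisfy \eqref{eq:ld} for some fixed $\alpha, \delta, C > 0$. Suppose that $t = 2$ and $1/\alpha < 2 - 0.044560$, or that $t = 4$ and $1/\alpha < 4 - 0.103974$. Then for large $X$
\[
\sum_{\nu(j) \leq t} a(j) \gg \frac{X}{\log X}.
\]
\end{theorem}

{\itshape Technical notes.} Greaves works with finite sequences of integers, and real weights reduce to this case by scaling and rounding. His density hypothesis holds since $\omega(p) = \frac1p + O(p^{-2})$. The power saving in \eqref{eq:ld} absorbs any divisor function in his remainder terms.

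\section{Multiplicities and negligible sets}\label{sec:mult}

By Lemma \ref{lem:local}, $N_q(x)$ detects whether $q \mid \Disc(x)$ when $\Disc(x)$ is squarefree. For other $x$ it can be large, and we first show that this rarely happens.

\begin{lemma}\label{lem:moment}
Let $x$ run over the $G(\Z)$-orbits on $V(\Z)$ with $0 < |\Disc(x)| \leq X$. Then $\sum_x N(x)^2 \ll X^{1 + \epsilon}$. Moreover, only $O(X^{1 + \epsilon}/R)$ of these orbits have a prime $p > R$ with $p^2 \mid \Disc(x)$ and $p^2 \nmid \Disc(K_x)$.
\end{lemma}

\begin{proof}
Let $K$ be an \'etale algebra of degree $n$ and discriminant $D_K$, with $|D_K| \leq X$, and let $x_K$ correspond to its maximal order. Each orbit with $K_x = K$ contains some $\gamma x_K$ with $\gamma \in G(\Z) \backslash G(\Q)$, and this coset is determined by its images in the sets $G(\Z_p) \backslash G(\Q_p)$. Hence
\[
\sum_{K_x = K} \frac{N(x)^2}{|\Disc(x)|} \leq \frac{1}{|D_K|} \prod_p \ \sum_{\substack{\gamma \in G(\Z_p) \backslash G(\Q_p) \\ \gamma x_K \in V(\Z_p)}} (1 + N_p(\gamma x_K))^2 \, \Big| \frac{\Disc(\gamma x_K)}{D_K} \Big|_p.
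\]
By \eqref{eq:jacobian} and Lemma \ref{lem:local}, the terms with $p^2 \mid \Disc(\gamma x_K)$ contribute $O(p^{v_p(D_K) - 2})$ to the factor at $p$. Any other term corresponds to the maximal order, so comes from the trivial coset. It equals $1$ if $p \nmid D_K$ and $4$ if $p \, \| \, D_K$. Now $v_p(D_K)$ is bounded, and is at most $n - 1$ for $p \geq 5$. So the product is $\ll X^{\epsilon} \prod_{p^3 \mid D_K} p$, and the first claim will follow from
\begin{equation}\label{eq:algebras}
\sum_{|D_K| \leq X} \frac{1}{|D_K|} \prod_{p^3 \mid D_K} p \ll X^{\epsilon}.
\end{equation}
So will the second, because restricting one factor to the terms with $p^2 \mid \Disc(\gamma x_K)$ gains $\sum_{p > R, \, p^2 \nmid D_K} p^{v_p(D_K) - 2} \ll X^{\epsilon}/R$.

For $n = 3$, \eqref{eq:algebras} follows from the Davenport--Heilbronn theorem (see \cite{BST}). For $n = 4$, let $K'$ be the cubic resolvent algebra of $K$. Then $D_K = D_{K'} f^2$ for an integer $f$, and each $p \geq 5$ with $p^3 \mid D_K$ divides $f$. Given $K'$, the algebra $K$ is determined by a class in $K'^{\times}/K'^{\times 2}$ with even valuation away from $2 D_K$ (compare \cite{Baily}). So there are $\ll X^{\epsilon} \#\Cl(K')[2]$ choices of $K$ for each pair $(K', f)$. Finally $\sum_{|D_{K'}| \leq X} \#\Cl(K')[2] / |D_{K'}| \ll X^{\epsilon}$. This follows from genus theory when $K'$ is not a field, and from the boundedness of the average of $\#\Cl(K')[2]$ over cubic fields \cite[Theorem 5]{B_quartic}. Summing $1/f$ over $f \leq X$ gives \eqref{eq:algebras}.
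\end{proof}

Fix a compact set $\cB \subset V^{\circ}$. For a function $E \geq 0$ with $E(g \gamma^{-1}, \gamma x) = E(g, x)$ for all $\gamma \in \Gamma$, write
\[
\cI(E) = \int_{H/\Gamma} \sum_{x \in V(\Z), \ gx \in T\cB} E(g, x) \, dg.
\]
We claim that
\begin{equation}\label{eq:orbit}
\text{each $G(\Z)$-orbit contributes $O(1)$ to $\cI(1)$.}
\end{equation}
Indeed, after unfolding, the orbit of $x$ contributes at most the measure of $\{ \gamma \in H \cdot G(\Z) : \gamma x \in T\cB \}$. This set lies in a right translate of $\{ \gamma \in H \cdot G(\Z) : \gamma \cB \cap \cB \neq \emptyset \}$, which is compact because $G(\R)$ acts on $V^{\circ}$ with open orbits and finite stabilizers. Lemma \ref{lem:moment} now gives
\begin{equation}\label{eq:N2}
\cI(N^2) \ll T^{d + \epsilon}.
\end{equation}

{\itshape The cusp.} Put $\lambda(g) = \lambda_1(g \Z^k)$. Represent each class in $H/\Gamma$ by a matrix whose columns form a reduced basis, of lengths $\lambda(g) = t_1 \leq \dots \leq t_k$ with $\prod t_i \asymp 1$. If $gx \in T\cB$, then the coefficient of $z_{i_1} \cdots z_{i_e}$ in each form of $x$ is $O(T t_{i_1} \cdots t_{i_e})$. For a small constant $c_{\cB} > 0$, let
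\[
\Omega = \{ g \in H/\Gamma : T \lambda(g)^e \geq c_{\cB} \}.
\]
If $g \notin \Omega$, the coefficients of $z_1^e$ vanish, and $x$ is reducible. If $g \in \Omega$, every coefficient ranges over an interval of length $\gg 1$, and there are $O(T^d)$ choices of $x$. If $\lambda(g) \geq 1/R$ with $R \geq 1$, then $|x| \ll T R^4$. We also recall that the set where $\lambda(g) < t$ has measure $O(t^k)$.

Let $\sq(x)$ be the product of the primes $p$ with $p^2 \mid \Disc(x)$.

\begin{lemma}\label{lem:negligible}
Let $2 \leq R \leq T^{1/4}$. Let $E$ be the characteristic function of those $(g, x)$ with $g \in \Omega$ for which $\lambda(g) < 1/R$, or $x$ is reducible, or $\sq(x) > R$. Then
\[
\cI(N E) \ll T^{d + \epsilon} R^{-1/100}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:N2} and Cauchy--Schwarz it suffices to prove $\cI(E) \ll T^{d + \epsilon} R^{-1/50}$. This bound covers all $g \in \Omega$ with $\lambda(g) < R^{-1/100}$. By \eqref{eq:orbit}, it also covers the orbits in the second part of Lemma \ref{lem:moment}. The remaining $x$ satisfy $|x| \ll Y := T R^{1/25}$. Since $Y^d \leq T^d R^{12/25}$, it is enough to show that there are $O(Y^{d + \epsilon}/R)$ of them. They are of three kinds.

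The reducible $x$ form a thin set, so by Cohen's theorem \cite{Cohen} they number $O(Y^{d - 1/2} \log Y)$.

If $\sq(x) > R$ has no prime factor greater than $R$, it has a divisor $r \in (R, R^2]$. Counting in residue classes modulo $r^2 \leq Y$ gives $\ll \sum_{r > R} Y^d r^{-2 + \epsilon}$ such $x$.

Finally, suppose that $p^2 \mid \Disc(K_x)$ for some $p > R$. Then $x \bmod p$ is a singular point of the hypersurface $\Disc = 0$. For otherwise some $x' \equiv x \pmod p$ has $p \, \| \Disc(x')$, so the order attached to $x$ over $\Z_p$ is the product of an \'etale ring and a quadratic ring, and $p^2 \nmid \Disc(K_x)$. The singular locus has codimension at least $2$ in $V$. The geometric sieve \cite[Theorem 3.3]{B_geosieve} therefore bounds the number of these $x$ by $O(Y^d/R + Y^{d-1})$.
\end{proof}

\section{Skew lattices}\label{sec:skew}

We next show that lattices with unusually many points carry few of the forms we count. Let $T \leq Y \leq T^2$ and $1 \leq R \leq L \leq T^{1/100}$. Call $M_\xi$ {\itshape skew} if
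\[
\lambda_1(M_\xi) \leq Y_1 := Y/L^2 \quad \text{and} \quad \lambda_m(M_\xi) > Y/L.
\]
Call $x \in V(\Z)$ {\itshape admissible} if it is irreducible, $|x| \leq Y$, and $\sq(x) \leq R$.

\begin{lemma}\label{lem:skew}
Let $Q \leq T^{d \alpha_n}$. There are $\ll T^{\epsilon} R^3 Y^d / L$ triples $(q, \xi, x)$ such that $q \sim Q$, $\xi \in \cF_q$, $M_\xi$ is skew, and $x \in V_\xi$ is admissible.
\end{lemma}

\begin{proof}
For $M = M_\xi$ write $\cN(y) = \#\{ f \in M : |f| \leq y \} \asymp \prod_i (1 + y/\lambda_i)$. We bound the sum of $\cN(Y)^{k-1}$ over those skew $M_\xi$ for which $V_\xi$ contains an admissible point. Call a nonzero form {\itshape separable} if it has no repeated factor.

\medskip
{\itshape Lattices containing a separable form $f_0$ with $|f_0| \leq Y_1$.} For each $f$, one of the forms $f + j f_0$ with $0 \leq j \leq 4$ is separable. So $M$ contains $\gg \cN(Y_1)$ separable forms of norm at most $5 Y_1$. Since $M$ is skew, $\cN(Y) \ll L^{2m - 1} \cN(Y_1)$. It therefore suffices to prove
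\begin{equation}\label{eq:skew1}
\sum_{q, \xi} \cN(Y_1) \, \cN(Y)^{k - 2} \ll T^{\epsilon} R^3 \, Y_1^m \, Y^{d - m}.
\end{equation}
If $n = 3$, a separable $f$ with $|f| \leq 5Y_1$ lies in $N(f) \ll T^{\epsilon} \ct(f)$ lattices. As $\ct(f)$ is bounded on average, \eqref{eq:skew1} follows.

Let $n = 4$, and for each $M$ fix an admissible $(A, B) \in M^2$. Take $C, D \in M$ with $C$ separable, $|C| \leq 5 Y_1$, and $|D| \leq Y$. Put $D' = D + sA + tB$, with $s$ and $t$ random integers in $[1, \log T]$.

The pencil spanned by $A$ and $B$ has four distinct base points, none of them rational, whereas a singular point of $C$ is rational. So a generic member of the pencil avoids any singular point of $C$. It is transverse to $C$ at the base points, and by Bertini's theorem it is transverse elsewhere. Thus $\Disc(C, sA + tB)$ is a nonzero polynomial in $s$ and $t$. It is the top degree part of $\Disc(C, D')$, which therefore vanishes with probability $O(1/\log T)$.

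Let $p \mid q$ and $p \nmid \sq(A, B)$. Modulo $p$, the forms $A$ and $B$ are independent and $\det(sA + tB)$ is a nonzero polynomial. Call $p$ {\itshape exceptional} if, modulo $p$, the conic $D'$ is singular or is a multiple of $C$. This has probability $O(1/p + 1/\log T)$. So the sum of $\log p$ over exceptional primes has expectation $O(\log \log T)$. We may thus choose $s$ and $t$ so that $\Disc(C, D') \neq 0$ and the product of the exceptional primes is $(\log T)^{O(1)}$. If $p$ is not exceptional, then $N_p(C, D') \leq 2$ when $p \nmid \ct(C)$, and $N_p(C, D') = p + 1$ otherwise. Hence
\begin{equation}\label{eq:skew2}
N_q(C, D') \ll T^{\epsilon} R^3 \ct(C).
\end{equation}
In this way each $M$ yields $\gg \cN(Y_1) \cN(Y) (\log T)^{-2}$ distinct pairs $(C, D') \in M^2$ of nonzero discriminant which satisfy \eqref{eq:skew2}. Each pair arises from $O(T^{\epsilon})$ moduli, since $q \mid \Disc(C, D')$. Summing \eqref{eq:skew2} over $|C| \leq 5 Y_1$ and $|D'| \ll Y \log T$ gives \eqref{eq:skew1}.

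\medskip
{\itshape The remaining lattices.} A shortest vector of $M$ now has the form $\ell^2 \ell'$, where $\ell$ is a primitive linear form and $\ell'$ has degree $e - 2$. Put $c = \ct(\ell')$, so that $c |\ell|^2 \ll \lambda_1$. For each $p \mid q$ with $p \nmid c$, the point of the flag lies on $\ell = 0$. So the number of $(q, \xi)$ with given $c$ and $\ell$ is
\[
\ll T^{\epsilon} \sum_{q \sim Q} q^{b - 2} \gcd(q, c) \ll T^{\epsilon} Q^{b - 1}.
\]

If $n = 4$, then $\lambda_2 \gg Y_1$, because the sum of two independent forms of rank one is separable. Hence $\cN(Y) \ll L^{10} Y / (c |\ell|^2)$. The sum of $c^{-2} |\ell|^{-4}$ converges, so the total is $\ll T^{\epsilon} L^{20} Y^2 Q^3$. This is acceptable, as $Q^3 \leq T^{9.3}$.

If $n = 3$, then $\lambda_3 \gg Y_1$, because $\Disc$ does not vanish on a hyperplane. Hence $\cN(Y) \ll L^4 Y^2 / (c |\ell|^2)^2$. Let $x \in M$ be admissible, and evaluate its two partial derivatives at a primitive integral zero of $\ell$. They are $O(Y |\ell|^2)$, divisible by $q/\gcd(q, c)$, and not both zero. So $Q \ll Y c |\ell|^2$, and the total is
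\[
\ll T^{\epsilon} L^4 Y^3 \sum_{c |\ell|^2 \ll Y} \frac{1}{c |\ell|^2} \ll T^{\epsilon} L^4 Y^3,
\]
which is again acceptable.
\end{proof}

\section{Averages along unipotent orbits}\label{sec:ergodic}

Let $r$ be a positive integer, and let $\psi_r$ be the characteristic function of the condition $r^2 \mid \Disc(x)$. For $\phi \in C_c^{\infty}(V^{\circ})$ define
\[
I_q(\phi) = I_q(\phi; T, r) = \int_{H/\Gamma} \sum_{x \text{ irreducible}} \psi_r(x) N_q(x) \phi(gx/T) \, dg,
\]
and put $\langle \phi \rangle_q = I_q(\phi)/\#\cF_q$. These quantities do not change if $\phi$ is replaced by $\phi \circ h$ with $h \in H$. On $\cY_q$ we consider the function
\[
F_\phi(g, \xi) = \sum_{x \in V_\xi} \psi_r(x) \phi(gx/T).
\]
The part $F^{\rm irr}$ of this sum coming from irreducible $x$ has mean $\langle \phi \rangle_q$. We retain the reducible $x$ in $F_\phi$ because the comparison of lattices in Section \ref{sec:drift} need not preserve irreducibility.

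\medskip
{\itshape Assumptions.} In this section and the next, $\alpha < \alpha_n$ is fixed and $T^{1/4} \leq Q \leq T^{d\alpha}$. We let $\cQ$ be {\itshape any} nonempty set of moduli $q \sim Q$. Write $\cF$ and $\cY$ for the disjoint unions of the $\cF_q$ and the $\cY_q$ over $q \in \cQ$, and put
\[
\mu = \sum_{q \in \cQ} \frac{\#\cF_q}{\#\cF} \mu_q, \qquad v = \frac{T^d}{\#\cF}, \qquad S = (\#\cF)^{1/\kappa} \, T^{-\delta_0}.
\]
We have $T^{1/4} \leq \#\cF \ll Q^b$. By \eqref{eq:alpha} it follows that $S^{\sigma} v \gg T^{d(1 - \alpha/\alpha_n) - \delta_0}$ and $S \ll T^{d/(\kappa - \sigma)}$. We may therefore fix $\delta_0 = \delta_0(\alpha) > 0$ so that
\begin{equation}\label{eq:S}
S^{\sigma} \min(1, v) \gg T^{\delta_0}, \qquad S \ll T^{3/8}.
\end{equation}
For a function $F$ on $\cY$, write $A_t F(y) = \frac1S \int_t^{t + S} F(u_s y) \, ds$.

\begin{proposition}\label{prop:ergodic}
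There is $\delta_1 = \delta_1(\alpha) > 0$ such that, for each $\phi \in C_c^{\infty}(V^{\circ})$ and uniformly in $\cQ$, $r$, and $t$,
\[
\mu \big\{ y \in \cY : |A_t F_\phi(y) - \langle \phi \rangle_q| > v T^{-\delta_1} \big\} \ll T^{-\delta_1}.
\]
Here $q$ is the modulus for which $y \in \cY_q$.
\end{proposition}

\begin{proof}
Let $\cB \subset V^{\circ}$ be a compact neighborhood of the support of $\phi$. Let $F^+(g, \xi)$ count the irreducible $x \in V_\xi$ with $gx \in T\cB$. By \eqref{eq:N2}, $\| F^+ \|_1 \leq \cI(N)/\#\cF \ll v T^{\epsilon}$. Let $R$ be a small fixed power of $T$, and call a function {\itshape negligible} if its $L^1(\mu)$ norm is $\ll v T^{\epsilon} R^{-1/100}$.

Let $F_1$ equal $F^{\rm irr}$ where $F^+ \leq R^{3000} (1 + v)$, and zero elsewhere. We claim that $F^{\rm irr} - F_1$ is negligible. By Lemma \ref{lem:negligible} we need only count $x$ with $\sq(x) \leq R$, at points with $\lambda(g) \geq 1/R$. These $x$ are admissible for some $Y \asymp T R^4$. Take $L = R^{100}$. If $M_\xi$ is not skew, then
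\[
F^+(g, \xi) \ll L^{2d} + Y^d Q^{-b} \ll R^{2400} (1 + v),
\]
so $F^{\rm irr} = F_1$ at this point. By Lemma \ref{lem:skew}, the skew lattices contribute $\ll v T^{\epsilon} R^{3 + 48 - 100}$ to the norm. This proves the claim.

The function $F_\phi 1_\Omega - F^{\rm irr}$ is negligible by Lemma \ref{lem:negligible}. So is $F^{\rm irr} - \chi_R * F^{\rm irr}$, which is $O(F^+/R)$. Hence $F_\phi 1_\Omega - \chi_R * F_1$ is negligible. Let $\overline{F}_1$ be the function equal to $\int F_1 \, d\mu_q$ on each $\cY_q$; then $\overline{F}_1 - \langle \phi \rangle_q$ is negligible as well.

We have $\| F_1 \|_2^2 \ll R^{3000} T^{\epsilon} v (1 + v)$. Expanding the square and applying \eqref{eq:gap} on each $\cY_q$, and then using \eqref{eq:S}, we obtain
\[
\| A_t (\chi_R * F_1) - \overline{F}_1 \|_2^2 \ll R^{O(1)} T^{\epsilon} S^{-\sigma} v (1 + v) \ll R^{O(1)} T^{\epsilon - \delta_0} v^2.
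\]
If $R$ is a small enough power of $T$, we conclude that $A_t (F_\phi 1_\Omega) - \langle \phi \rangle_q$ is negligible.

Finally, $A_t F_\phi(y) = A_t (F_\phi 1_\Omega)(y)$ unless $u_s g \notin \Omega$ for some $s \in [t, t + S]$. In that case $\lambda(u_{t + j} \, g) \ll T^{-1/e}$ for some integer $j \in [0, S]$. This happens on a set of measure $\ll S T^{-k/e} \ll T^{3/8 - 2/3}$. The proposition follows from Markov's inequality.
\end{proof}

\section{Divergence of nearby orbits: Invariance under $\tH$}\label{sec:drift}

We regard a positively oriented basis of $M_\xi$ as an integer matrix $\beta$, and write $\bar{\beta} = q^{-2/m} \beta \in \SL_m(\R)$. We first check that distinct flags give lattices which are not too close.

\begin{lemma}\label{lem:separation}
Let $q, q' \sim Q$. Let $\xi \in \cF_q$ and $\xi' \in \cF_{q'}$ be distinct, with bases $\beta$ and $\beta'$ such that $\bar{\beta}$ and $\bar{\beta}'$ are bounded. Suppose that $g' \bar{\beta}' = \exp(Z) g \bar{\beta}$, where $Z \in \fr$ and $g, g'$ lie in a sufficiently small fixed neighborhood of the identity in $H$. Then $|Z| \gg Q^{-2b}$.
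\end{lemma}

\begin{proof}
The polynomial $\Disc \circ \bar{\beta}$ in $d$ variables has coefficients in $q^{-b} \Z$, and similarly for $\bar{\beta}'$. As $H$ preserves $\Disc$, the two polynomials differ by $O(|Z|)$. If $|Z| Q^{2b}$ is small they are therefore equal, and $\exp(Z)$ preserves $\Disc$. The stabilizer of $\Disc$ in $\tH$ has Lie algebra $\fh$, since $\fr$ is irreducible and $\tH$ has an open orbit. Hence $Z = 0$.

The values of $\Disc$ on $V_\xi$ have greatest common divisor $q$. Indeed, for each $p$ there are $x$ with $p \nmid \Disc(x)$, and for odd $p$ there are $x$ with $p \, \| \Disc(x)$, whose flag can be moved to any other by $\Gamma$. So the values of $\Disc \circ \bar{\beta}$ on $\Z^d$ generate $q^{1 - b} \Z$, and $q = q'$.

Now $h = g'^{-1} g$ maps $M_\xi$ onto $M_{\xi'}$. Considering the forms $\ell^e$, we see that $h$ sends each rational linear form $\ell$ to a multiple of a rational one. Thus on linear forms $h$ acts as a scalar $c$ times a rational matrix. Both $c^e$ and $c^k$ are rational, so $c$ is. Since $q$ is squarefree, a rational linear form $\ell$ is integral if and only if $q \ell^e \in M_\xi$, and likewise for $\xi'$. Therefore $h \in \Gamma$, and $h = 1$ because it is near the identity. So $M_\xi = M_{\xi'}$, and Lemma \ref{lem:local} gives $\xi = \xi'$, a contradiction.
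\end{proof}

For $Z \in \tfh$ write $\partial_Z \phi(x) = \frac{d}{dt} \phi(\exp(tZ) x) |_{t = 0}$.

\begin{proposition}\label{prop:invariance}
There is $\delta_2 = \delta_2(\alpha) > 0$ such that, for fixed $\phi \in C_c^{\infty}(V^{\circ})$ and $Z \in \tfh$, and all $r \leq T^{\delta_2}$,
\[
\sum_{q \sim Q} |I_q(\partial_Z \phi; T, r)| \ll T^{d - \delta_2}.
\]
\end{proposition}

\begin{proof}
By $H$-invariance we may assume that $Z \in \fr$. Put $\eta = T^{-\min(\delta_0/10, \, \delta_1/2)}$, and suppose that $r \leq 1/\eta$. We will show that every nonempty set $\cQ$ contains a modulus $q$ with
\begin{equation}\label{eq:goal}
\langle \partial_Z \phi \rangle_q \ll \eta^{1/4} v.
\end{equation}
Apply this to the set of $j$ moduli for which $|I_q(\partial_Z \phi)|$ is largest. It shows that the $j$th largest value is $\ll \eta^{1/4} T^{d + \epsilon}/j$, and summing over $j$ proves the proposition.

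\medskip
{\itshape Reduction to one direction.} By Burnside's theorem there are finitely many $h_i \in H$ such that the $\Ad(h_i)$ span the endomorphisms of $\fr$. Let $\Phi$ be the set of functions $\phi \circ h_i$. For any unit vector $Z_* \in \fr$, our $Z$ is a linear combination of the $\Ad(h_i) Z_*$ with bounded coefficients. Also
\[
\langle \partial_{\Ad(h_i) Z_*} \phi \rangle_q = \langle \partial_{Z_*} (\phi \circ h_i) \rangle_q.
\]
So \eqref{eq:goal} follows if we find $q \in \cQ$ and {\itshape some} unit vector $Z_* \in \fr$ with
\begin{equation}\label{eq:goal2}
\langle \partial_{Z_*} \varphi \rangle_q \ll \eta^{1/4} v \quad \text{for all } \varphi \in \Phi.
\end{equation}

{\itshape Generic points.} Choose a nonnegative $\phi^+ \in C_c^{\infty}(V^{\circ})$ equal to $1$ near the supports of all $\varphi \in \Phi$. Let $\Phi^*$ consist of $\phi^+$, the members of $\Phi$, and the derivatives of the latter along a basis of $\fr$. Our {\itshape sample times} are $t = 0$ and the numbers $t = (1 + \eta)^j \in [1, T^{C_0}]$, where $C_0$ is a large absolute constant. Call $y \in \cY_q$ {\itshape generic} if $\langle \phi^+ \rangle_q \leq \eta^{-1/4} v$ and
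\[
|A_t F_\varphi(y) - \langle \varphi \rangle_q| \leq \eta v
\]
for all $\varphi \in \Phi^*$ and all sample times $t$. By \eqref{eq:N2} and Proposition \ref{prop:ergodic}, the other points have $\mu$-measure $\ll \eta^{1/4} T^{\epsilon} + \eta^{-1} T^{-\delta_1} \log T = o(1)$.

Define a norm on $\tfh$, and neighborhoods of the identity in $H$, by
\[
\| U \| = \max_{0 \leq s \leq S/\eta} |\Ad(u_s) U|, \qquad \cD(\rho) = \{ \exp(U) : U \in \fh, \ \| U \| \leq \rho \}.
\]
Let $C_1$ be a large constant, and let $c_1 > 0$ be small in terms of it. Call $y$ {\itshape very generic} if $hy$ is generic for all but a proportion $c_1$ of $h \in \cD(C_1 \eta)$. By Fubini's theorem and the invariance of $\mu$, the very generic points have measure $1 - o(1)$.

\medskip
{\itshape Two nearby lattices.} Fix a small neighborhood $\cO$ of the identity in $H$. By the above and Lemma \ref{lem:nondiv}, at least half of the $\xi \in \cF$ have two properties: $M_\xi$ has a basis $\beta_\xi$ with $\bar{\beta}_\xi$ bounded, and $(g, \xi)$ is very generic for all $g$ in a set $\cO_\xi \subseteq \cO$ of volume $\gg 1$.

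Among these we select $\gg \eta \, r^{-2m^2} \#\cF \geq \eta^{73} \#\cF$ flags whose moduli lie in an interval of length $\eta Q$, and whose matrices $\beta_\xi$ are all congruent modulo $r^2$. If $n = 3$, the Gram matrices of the $\bar{\beta}_\xi$ for the pairing \eqref{eq:pairing} are integral and bounded, so we may also assume that they are all equal. Then the $\bar{\beta}_\xi$ lie in a single right coset of $\tH$. Within this coset consider the sets
\[
\{ \exp(U) \, g \bar{\beta}_\xi : U \in \fr, \ \| U \| \leq \eta, \ g \in \cO_\xi \}.
\]
They lie in a region of bounded Haar measure. By \eqref{eq:bowen}, each has measure
\[
\gg \eta^{\dim \fr} (S/\eta)^{-\kappa} \geq \eta^{60} \, T^{\kappa \delta_0} / \#\cF.
\]
The sum of their measures is $\gg \eta^{133} T^{21 \delta_0}$, which tends to infinity. So two of them meet. We obtain distinct $\xi \in \cF_q$ and $\xi' \in \cF_{q'}$, with bases $\beta$ and $\beta'$, and elements $g_0 \in \cO_\xi$ and $g_0' \in \cO_{\xi'}$, such that
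\[
g_0' \bar{\beta}' = \exp(-U') \exp(U) \, g_0 \bar{\beta}, \qquad \| U \|, \| U' \| \leq \eta.
\]

{\itshape Making the displacement transverse.} Write $\exp(-U') \exp(U) = h_0 \exp(Z_0)$, with $h_0 \in H$ and $Z_0 \in \fr$ small. Near the identity such a decomposition is unique and smooth. By continuity in $s$, it commutes with conjugation by $u_s$ for $0 \leq s \leq S/\eta$. Hence $h_0 \in \cD(O(\eta))$ and $\| Z_0 \| \ll \eta$.

For $h \in \cD(\eta)$ put $g = h g_0$, $g' = h h_0^{-1} g_0'$, and $Z_1 = \Ad(h) Z_0$. Then
\begin{equation}\label{eq:pair}
g' \bar{\beta}' = \exp(Z_1) \, g \bar{\beta}, \qquad Z_1 \in \fr, \qquad \| Z_1 \| \ll \eta.
\end{equation}
In particular $|Z_0| \gg Q^{-2b}$, by Lemma \ref{lem:separation}. Both $h$ and $h h_0^{-1}$ lie in $\cD(C_1 \eta)$, whose volume is comparable to that of $\cD(\eta)$. So for at least half of all $h \in \cD(\eta)$, both $y = (g, \xi)$ and $y' = (g', \xi')$ are generic.

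Put $Z(s) = \Ad(u_s) Z_1$, a polynomial in $s$ of degree at most $6$. The quotient $|Z'(0)|^2/|Z_0|^2$ is a polynomial function of $h$. It does not vanish identically, since $\fr$ is irreducible, and it ranges over a compact family as $Z_0$ varies. By the Remez inequality, it is smaller than $\rho$ only on a subset of $\cO$ of volume $O(\rho^c)$, with $c > 0$ absolute. Since $\cD(\eta)$ has volume at least $T^{-O(1)}$, we may choose $h$ so that $y$ and $y'$ are generic and
\begin{equation}\label{eq:speed}
|Z'(0)| \geq T^{-O(1)},
\end{equation}
with an exponent independent of $C_0$.

\medskip
{\itshape The drift.} Let $s_*$ be the least $s > 0$ with $|Z(s)| = \eta^{1/2}$, and put $Z_* = \eta^{-1/2} Z(s_*)$. By \eqref{eq:pair}, $s_* > S/\eta$. As $Z(s)$ has bounded degree, $|Z'(s)| \ll \eta^{1/2}/s_*$ on $[0, 2 s_*]$. Comparing with \eqref{eq:speed} shows that $2 s_* \leq T^{C_0}$, if $C_0$ was chosen large enough. So there is a sample time $t_* \in [s_*, (1 + \eta) s_*]$, and
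\begin{equation}\label{eq:windows}
Z(s) =
\begin{cases}
O(\eta) & \text{for } s \in [0, S], \\
\eta^{1/2} Z_* + O(\eta) & \text{for } s \in [t_*, t_* + S].
\end{cases}
\end{equation}

The map $x \mapsto x' = \beta' \beta^{-1} x$ is a bijection from $V_\xi$ to $V_{\xi'}$. We have $x' \equiv x \pmod{r^2}$, so that $\psi_r(x') = \psi_r(x)$. By \eqref{eq:pair},
\[
u_s g' x' = (q'/q)^{2/m} \exp(Z(s)) \, u_s g x,
\]
and $q'/q = 1 + O(\eta)$. For $\varphi \in \Phi$, Taylor's theorem and \eqref{eq:windows} now give
\begin{align*}
A_0 F_\varphi(y') & = A_0 F_\varphi(y) + O\big( \eta \, A_0 F_{\phi^+}(y) \big), \\
A_{t_*} F_\varphi(y') & = A_{t_*} F_\varphi(y) + \eta^{1/2} A_{t_*} F_{\partial_{Z_*} \varphi}(y) + O\big( \eta \, A_{t_*} F_{\phi^+}(y) \big).
\end{align*}
Both points are generic, so these become
\begin{align*}
\langle \varphi \rangle_{q'} & = \langle \varphi \rangle_q + O(\eta^{3/4} v), \\
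\langle \varphi \rangle_{q'} & = \langle \varphi \rangle_q + \eta^{1/2} \langle \partial_{Z_*} \varphi \rangle_q + O(\eta^{3/4} v).
\end{align*}
Subtracting eliminates $q'$ and proves \eqref{eq:goal2}.
\end{proof}

\section{Conclusion of the proofs}\label{sec:conclusion}

Let $\omega_r(q)$ be the mean value of the periodic function $\psi_r N_q$ on $V(\Z)$. The mean of $N_p$ is $p^{-b} \#\cF_p \ll 1/p$. So for squarefree $r$, Lemma \ref{lem:local} gives
\begin{equation}\label{eq:omega}
\omega_r(q) \ll (qr)^{\epsilon} \, \frac{\gcd(q, r)}{q r^2}.
\end{equation}

\begin{proposition}\label{prop:count}
For each $\alpha < \alpha_n$ there is $\delta_3 > 0$ such that, for fixed $\phi \in C_c^{\infty}(V^{\circ})$, all $Q \leq T^{d\alpha}$, and all squarefree $r \leq T^{\delta_3}$,
\[
\sum_{q \sim Q} \Big| T^{-d} I_q(\phi; T, r) - \omega_r(q) \int \phi \Big| \ll T^{-\delta_3}.
\]
\end{proposition}

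\begin{proof}
First let $Q \leq T^{1/4}$, and put $R = T^{1/1000}$. If $\lambda(g) \geq 1/R$, the function $\phi(gx/T)$ is supported in $|x| \ll T R^4$ and has gradient $O(R^3/T)$. Comparing sums with integrals in each residue class modulo $q r^2$, we find that
\[
\sum_{x \in V(\Z)} \psi_r(x) N_q(x) \phi(gx/T) = \omega_r(q) T^d \Big( \int \phi + O(R^{51} q r^2/T) \Big).
\]
The other $g$ have measure $O(R^{-2})$. Lemma \ref{lem:negligible} bounds their contribution, and that of the reducible $x$, after summation over $q$. This proves the proposition in this range.

Now let $Q > T^{1/4}$. The function $\phi(x) - 2^{-d} \phi(x/2)$ has integral zero on each component of $V^{\circ}$. It is therefore the divergence of a smooth vector field compactly supported in $V^{\circ}$. Let the $Z_i$ form a basis of $\tfh$. The vector fields $x \mapsto Z_i x$ have divergence zero, and they span the tangent space at every point of $V^{\circ}$. Hence
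\[
\phi(x) - 2^{-d} \phi(x/2) = \sum_i \partial_{Z_i} \phi_i(x)
\]
for some fixed $\phi_i \in C_c^{\infty}(V^{\circ})$. Proposition \ref{prop:invariance} shows that, for $T \leq T' \leq Q^4$,
\[
\sum_{q \sim Q} \big| T'^{-d} I_q(\phi; T', r) - (2T')^{-d} I_q(\phi; 2T', r) \big| \ll T'^{-\delta_2}.
\]
We sum this over $T' = T, 2T, 4T, \dots$ up to $Q^4$, and apply the first case to the first $T'$ which exceeds $Q^4$.
\end{proof}

\noindent {\bf Proof of Theorem \ref{thm:ld}:}
Put $T = X^{1/d}$ and $R = T^{\delta_3/2}$, where we may assume $\delta_3 \leq \frac12$. The characteristic function of squarefree discriminants is $\sum_r (-1)^{\nu(r)} \psi_r(x)$, with $r$ running over squarefree integers. The terms with $r > R$ vanish unless $\sq(x) > R$, and their sum is always $O(T^{\epsilon})$. By Lemmas \ref{lem:local} and \ref{lem:negligible},
\[
\sum_{q \leq X^{\alpha}} \Big| \sum_{j \equiv 0 \ (q)} a(j) - \sum_{r \leq R} (-1)^{\nu(r)} I_q(\phi; T, r) \Big| \ll X^{1 + \epsilon} R^{-1/100}.
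\]
By Proposition \ref{prop:count} we may replace each $I_q(\phi; T, r)$ by $\omega_r(q) X \int \phi$, at a total cost of $O(X^{1 + \epsilon}/R)$. By \eqref{eq:omega} we may then extend the sum to all squarefree $r$ at the same cost. The completed sum is an Euler product, and Lemma \ref{lem:local} gives
\[
\sum_r (-1)^{\nu(r)} \omega_r(q) = \mathfrak{S} \prod_{p \mid q} \frac{\Vol\{ x \in V(\Z_p) : p \, \| \Disc(x) \}}{\Vol\{ x \in V(\Z_p) : p^2 \nmid \Disc(x) \}}.
\]
For odd $p$, the sum of $1/\#\Aut(K)$ over the unramified \'etale $\Q_p$-algebras of degree $n$ is $1$. So is the sum over those with discriminant exponent $1$. By \eqref{eq:jacobian}, the factor at $p$ is therefore $p^{-1}/(1 + p^{-1}) = \omega(p)$. $\Box$

\vspace{2ex}

\noindent {\bf Proof of Theorems \ref{thm:ap3} and \ref{thm:ap4}:}
Choose a nonzero $\phi \geq 0$ supported in $0 < |\Disc(x)| < 1$, within the real orbit of any desired signature. We have
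\begin{align*}
1/\alpha_3 & = 647/336 = 1.9255\ldots < 2 - 0.044560, \\
1/\alpha_4 & = 128/33 = 3.8787\ldots < 4 - 0.103974.
\end{align*}
Theorems \ref{thm:ld} and \ref{thm:greaves}, with $\alpha$ slightly smaller than $\alpha_n$, give $\sum_{\nu(j) \leq t} a(j) \gg X/\log X$, where $t = 2$ for $n = 3$ and $t = 4$ for $n = 4$.

Each $x$ counted in \eqref{eq:aj} is irreducible with squarefree discriminant. It therefore corresponds to the maximal order of a field $K$ of degree $n$ with $\Disc(K) = \Disc(x)$. Each such field arises from a single $G(\Z)$-orbit, which has weight $O(1)$ by \eqref{eq:orbit}. So there are $\gg X/\log X$ of these fields. $\Box$

\end{document}
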